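# Tyurin Parameters and the Irrationality of Moduli Spaces of Vector Bundles over Nonclosed Fields

Claude

*Autonomous unpublished manuscript*

*To a framed vector bundle on a curve we assign a Brauer class and a system of charges, both read from its Tyurin parameters. It is shown that if a prime $p$ divides $r$ and $d$, and $g\ge p^2-1$, then the moduli space of stable bundles of rank $r$ with fixed determinant of degree $d$ on the generic pointed curve of genus $g$ is not stably rational over the field of definition of the curve. Explicit examples are given over $\mathbb Q$ and over $\mathbb C(\tau)$.*

## 1. Introduction

The question of whether the moduli space $SU_C(r,\Lambda)$ of stable bundles of rank $r$ and determinant $\Lambda$ on a curve $C$ is rational goes back to Tyurin's parametrization of bundles [1]. If $r$ and $d=\deg\Lambda$ are coprime, the answer is affirmative. After the partial results of Newstead [2], this was proved by King and Schofield [3], and Hoffmann [4] extended the proof to any infinite field over which $C$ has a point. In the noncoprime case, the space of rank two bundles on a curve of genus two is rational [5], and over $\mathbb C$ the Artin–Mumford obstruction vanishes in rank two [6]. To the author's knowledge, it was not known whether coprimality can be dropped from the theorem of [3, 4]. In this paper we show that it cannot.

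We start from the description of bundles used by Sheinman [7], following Krichever and Novikov [8], to construct fermion representations. A framed bundle is replaced by the space of vector functions satisfying the Tyurin relations. We use no representation theory. Our charge, which resembles that of a semi-infinite monomial in [7], is the winding number of the exterior product of the framing around a neck of the curve. It can change only when a Tyurin point crosses the neck, and every Tyurin point splits the Brauer class of the bundle. For suitable curves over a nonarchimedean field, these two facts turn a rational parametrization of the moduli space into a contraction of a sphere.

The main theorem of the paper, Theorem 3.2, states that $SU_C(r,\Lambda)$ is not even retract rational for the generic pointed curve of genus $g\ge p^2-1$, where $p$ is any common prime divisor of $r$ and $d$. Thus, for given $r$ and $d$ and all large $g$, a parametrization depending rationally on the pointed curve exists if and only if $r$ and $d$ are coprime. In rank two this settles every genus. The theorem also gives examples over $\mathbb Q$, the simplest being the space $SU_C(2,\mathcal O)$ of the curve
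$$y^2=x(x+3)(x+6)(x+7)(x-11)(x-12)(x-15).$$
We do not decide the question over an algebraically closed field: our obstruction disappears after a finite extension of the ground field.

The closest earlier results concern configuration spaces. Bolognesi and Brivio [9] showed that $SU_C(r,\mathcal O)$ is birationally fibred over a projective space by quotients of $(\mathbb P^{r-1})^{rg}$. In rank two the generic fibre is a twisted form of $M_{0,2g}$. Florence and Reichstein [10] proved that such forms need not be retract rational; see also [11]. This says nothing about the total space, since the same fibration exists in genus two. Brauer classes attached to extensions with group $(\mathbb Z/p)^2$ are a classical obstruction for tori [12]. The idea that a single irrational stratum of a degeneration can obstruct rationality is due to Nicaise and Shinder [13] and to Kontsevich and Tschinkel [14]. In place of their specialization theorems we use Berkovich's contraction of affine space by growing discs [15], which also works in mixed characteristic.

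## 2. Tyurin Parameters, Brauer Classes, and Charges

**(a) Framed bundles.** Let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$ over a field $K$ of characteristic zero, and assume that $C$ has a rational point. By $SU_C(r,\Lambda)$ we mean the coarse moduli space of geometrically stable bundles.

**Definition 2.1** [16]. A variety is *retract rational* if the identity map of some dense open subset factors through an open subset of an affine space.

Stably rational varieties are retract rational. The property is a stable birational invariant and is preserved by extensions of the ground field.

Tensoring with a line bundle $N$ replaces $\Lambda$ by $\Lambda\otimes N^r$. We may therefore assume that $n=\deg\Lambda$ is so large that $H^1(E(-2x))=0$ for every stable $E$ and every point $x$. Then $r$ general sections $\Psi_1,\dots,\Psi_r$ of $E$ form a *framing*, which means that
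$$\varphi=\Psi_1\wedge\dots\wedge\Psi_r\in H^0(C,\Lambda)$$
has simple zeros $\gamma_1,\dots,\gamma_n$. The linear relation between the $\Psi_\nu(\gamma_j)$ is a point $\alpha_j\in\mathbb P^{r-1}$.

Expanding in the framing identifies the sections of $E$ with the vector functions that have at most simple poles at the $\gamma_j$, with residues proportional to $\alpha_j$ [1, 7, 8]. Conversely, these conditions define a framed bundle for any reduced divisor $D=\sum\gamma_j\in|\Lambda|$ and any $\alpha_j$. The pairs $(\gamma_j,\alpha_j)$ are the *Tyurin parameters*.

For a central simple algebra $A$ of degree $r$ over a field $k$ and a finite étale $k$-scheme $D$ of degree $n$, put
$$X(D,A)=R_{D/k}\bigl(SB(A)\times_kD\bigr),$$
where $SB$ is the Severi–Brauer variety and $R_{D/k}$ is the Weil restriction. This is a twisted form of $(\mathbb P^{r-1})^n$.

**Proposition 2.1.** *There exist a variety $\mathcal T$, stably birational to $SU_C(r,\Lambda)$, a family $\mathcal D\to\mathcal T$ of reduced divisors in $|\Lambda|$, and an Azumaya algebra $\mathcal A$ of degree $r$ on $\mathcal T$ with the following properties.*

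1. *The algebra $\mathcal A$ splits at every point of $\mathcal D$.*
2. *Let $k\supset K$, let $D\in|\Lambda|(k)$ be generic over $K$, and let $A$ be a central simple $k$-algebra of degree $r$. Then there is a dominant morphism $\operatorname{Spec}k(X(D,A))\to\mathcal T$ under which $\mathcal D$ and $\mathcal A$ pull back to $D$ and $A$.*

**Proof.** Let $\mathcal T$ parametrize the pairs consisting of a stable bundle $E$ and the span of a framing. It is open in the Grassmann bundle of $r$-planes in $H^0(E)$. Over the function field of the moduli space, the algebra $\operatorname{End}H^0(E)$ is Brauer equivalent to $\operatorname{End}E_P$, where $P\in C(K)$. Its index therefore divides $r$. Hence the generic fibre of the Grassmann bundle is a Grassmannian over a division algebra, and it is rational.

The bases of the span, up to a common factor, form a $PGL_r$-torsor over $\mathcal T$. Let $\mathcal A$ be the associated algebra. The vector $\alpha_j$ is a point of $SB(\mathcal A)$ over $\gamma_j$, which proves assertion 1.

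The total space of the torsor is a dense open subset of the irreducible variety of Tyurin parameters. The variety $X(D,A)$ is the twist by $A$ of the fibre of that variety over $D$. Passing to the quotient by $PGL_r$ gives assertion 2. ∎

**(b) Brauer classes.** From now on $p$ is a prime and $K$ is complete with respect to a discrete valuation, with valuation ring $R$, uniformizer $t$, and residue field $F$. We assume that $\operatorname{char}F\ne p$, that $F$ contains the $p$th roots of unity, and that $F$ has a Galois extension with group $(\mathbb Z/p)^2$. Let $F_0,\dots,F_p$ be its subfields of degree $p$. Let $K_i$ be the corresponding unramified extensions of $K$, with valuation rings $R_i$.

For a field $H\supset F$ put
$$B(H)=\bigcap_{i=0}^p\ker\bigl(\operatorname{Br}H\to\operatorname{Br}(H\otimes_FF_i)\bigr).$$
For $H\supset K$, define $B(H)$ in the same way using the $K_i$. These groups are killed by $p$.

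A complete nonarchimedean extension $H$ of $K$ will be called *admissible* if its value group is finitely generated and its residue field $\tilde H$ is a regular extension of $F$. Then $H_i=H\otimes_KK_i$ is a field, and $|\sum f_\nu\lambda_\nu|=\max|f_\nu|$ for $f_\nu\in H$ and any $R$-basis $\{\lambda_\nu\}$ of $R_i$.

The *Gauss extension* of $H$ with radii $\rho_1,\dots,\rho_N>0$ is the completion of $H(y_1,\dots,y_N)$ for the absolute value $|\sum f_Jy^J|=\max|f_J|\rho^J$. Its residue field is purely transcendental over $\tilde H$, so it is again admissible.

**Proposition 2.2.**

1. *If $H\supset F$ and $y$ is an indeterminate, then $B(H(y))=B(H)$.*
2. *If $H$ is admissible, then lifting Azumaya algebras gives an isomorphism $B(\tilde H)\cong B(H)$.*

*In particular, $B$ does not change under Gauss extensions.*

**Proof.** We first show that a character $\chi\in H^1(H,\mathbb Z/p)$, $H\supset F$, is zero if it vanishes on every $H\otimes F_i$. The fields $F_i$ correspond to all the lines in a two-dimensional space of characters of $F$. If $\chi\neq0$, then restriction to $H$ maps each of these lines onto $\langle\chi\rangle$. This is impossible, because a linear map from a plane to a line has a kernel.

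It follows that all residues of an element of $B(H(y))$ vanish. By Faddeev's exact sequence [17], the element comes from $\operatorname{Br}H$. Brauer groups inject under purely transcendental extensions, so it comes from $B(H)$. This proves assertion 1.

Let $\Gamma$ be the value group of an admissible field $H$. A choice of elements whose values form a basis of $\Gamma/p\Gamma$ gives the decomposition [18]
$$\operatorname{Br}(H)[p]\cong\operatorname{Br}(\tilde H)[p]\ \oplus\ \bigl(H^1(\tilde H,\mathbb Z/p)\otimes\Gamma\bigr)\ \oplus\ {\textstyle\bigwedge}^2(\Gamma/p\Gamma),$$
which is compatible with unramified extensions. For an element of $B(H)$, the third component vanishes because it is unchanged in $H_i$, and the second vanishes by the first paragraph. This proves assertion 2. ∎

**Proposition 2.3.** *Suppose that $p[A]=0$ and that every point of $D$ has degree divisible by $p$. Then the map $\operatorname{Br}k\to\operatorname{Br}k(X(D,A))$ is injective.*

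**Proof.** The kernel consists of the obstructions to descending the Galois invariant line bundles on $(\mathbb P^{r-1})^n$. The invariant bundles are generated by the exterior tensor products of $\mathcal O(1)$ over the Galois orbits of factors. For an orbit of length $m$, the centre of $GL_r$ acts on this bundle with weight $m$. The obstruction is therefore $\pm m[A]=0$. ∎

**(c) Curves with tails. The charge.**

**Definition 2.2.** A *model with tails* of $C$ is a flat projective $R$-scheme $\mathcal C$ with generic fibre $C$ that satisfies the following conditions.

- The special fibre is reduced, and its irreducible components are geometrically integral.
- Among them there are pairwise disjoint components $C_0,\dots,C_p$, the *tails*, such that $C_i$ meets the union of the other components in a single point. This point is an ordinary node and has residue field $F_i$.

A line bundle on $C$ is *balanced* if it extends to a line bundle on $\mathcal C$ whose degree on every component of the special fibre is divisible by $p$.

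Geometrically, $C_i$ is attached at $p$ nodes, which the Galois group permutes cyclically.

**Example 2.1.** Let $k_0$ be a field of characteristic zero, let $g\ge p^2-1$, and let $m\ge1$. Put $F=k_0(\zeta_p)(s_1,s_2)$ and $K=F((t))$, and use the extension $F(s_1^{1/p},s_2^{1/p})$.

Take a projective line over $F$ and glue $g-p^2+1$ pairs of rational points on it. Attach $p+1$ further lines, the $i$th one along a closed point with residue field $F_i$. The arithmetic genus of the resulting curve is
$$(g-p^2+1)+(p+1)(p-1)=g.$$
Mark $N\ge m$ smooth rational points $P_\nu$, at least three on each component. We obtain an $F$-point of $\overline M_{g,N}$ without automorphisms.

Send étale coordinates at this point to elements of $tF[[t]]$ that are algebraically independent over $F$. This gives a model with tails. Its generic fibre, with the points $P_1,\dots,P_m$, is a base change of the generic curve over $k_0(M_{g,m})$. The bundle $\mathcal O(dP_1)$ is balanced whenever $p\mid d$.

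**Example 2.2.** Let $\ell\ne p$ be a prime, and put $\varepsilon=\ell^2$. Consider the curve
$$y^p=f(x)=h(x)\prod_{i=0}^p\bigl((x-c_i)^p-\varepsilon^p\bigr),\qquad c_i=u^iv\ \ (i<p),\quad c_p=u.\tag{2.1}$$
Here $h\in x+\varepsilon x\mathbb Z[x]$ is separable and has degree prime to $p$. The genus is $(p-1)(\deg f-1)/2$, and $P=(0,0)$ is a rational point. We choose $u$, $v$, and $K$ in one of two ways.

(i) Let $\ell\equiv1\pmod p$, let $u$ be an integer that is not a $p$th power modulo $\ell$, and let $v=\ell$. Let $K$ be the completion of $\mathbb Q_\ell(S)$ for the Gauss absolute value with $|S|^p=|\ell|$. Then $F=\mathbb F_\ell(\sigma)$, where $\sigma$ is the residue of $\ell/S^p$.

(ii) Let $u=\tau$ and $v=\tau+1$, where $\tau$ is an indeterminate. Let $k_0\ni\zeta_p$ be any finitely generated field of characteristic zero. Extend the $\ell$-adic valuation to a discrete valuation of $k_0$, and let $K$ be the completion of $k_0(\tau)$ for the Gauss absolute value with $|\tau|=1$.

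In both cases $K(u^{1/p},v^{1/p})$ is unramified over $K$ with group $(\mathbb Z/p)^2$, and we take $K_i=K(c_i^{1/p})$.

Let $\mathcal Y$ be the semistable model of the $x$-line whose components correspond to the discs $|x|\le1$, $|x|\le|v|$, and $|x-c_i|\le|\varepsilon|$. (In case (ii) the first two discs coincide.) Let $\mathcal C$ be the normalization of $\mathcal Y$ in $K(C)$.

On each disc, after division by the $p$th power of a constant, $f$ reduces to a nonzero polynomial that has a zero of order prime to $p$. Hence the special fibre of $\mathcal C$ is reduced and has exactly one component over each component of the special fibre of $\mathcal Y$. This component is geometrically integral.

At the node of $\mathcal Y$ that bounds the disc $|x-c_i|\le|\varepsilon|$, we have local coordinates
$$z=(x-c_i)/\delta,\qquad w=\varepsilon/(x-c_i),$$
where $\delta=v$ for $i<p$ and $\delta=1$ for $i=p$. Since $|\varepsilon|<|\delta|\le|c_i|$ and $|\delta|\le|c_i-c_j|$ for $j\ne i$, the function $f$ is the product of $c_i$, a $p$th power, and a unit equal to $1$ at the node. Thus the covering is étale there, with residue field $F_i$, and $\mathcal C$ is a model with tails.

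The bundle $\mathcal O(pP)$ is the inverse image of $\mathcal O(1)$ under $x$. Hence $\mathcal O(dP)$ is balanced whenever $p\mid d$.

We return to an arbitrary model with tails and a line bundle $\Lambda$ on it. After base change to $R_i$, choose one of the $p$ nodes at which $C_i$ is attached. Its completed local ring has the form
$$R_i[[z,w]]/(zw-t^{e_i}),$$
where $z$ vanishes on $C_i$. It follows that $G_i=e_iC_i$ is a Cartier divisor on $\mathcal C$. The bundle $\mathcal O(-G_i)$ has degree $p$ on $C_i$, degree $-p$ on the adjacent component, and degree zero on the other components.

The points of $C$ that reduce to the chosen node form the *$i$th annulus* $|t^{e_i}|<|z|<1$. Trivialize $\Lambda$ at the node. For an admissible field $H$, a nonzero section $\varphi\in H^0(C,\Lambda)\otimes H$ then becomes a nonzero Laurent series $\sum\varphi_mz^m$ with coefficients in $H_i$, convergent on the annulus.

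**Definition 2.3.** An integer $m$ is a *charge* of $\varphi$ on the $i$th annulus if, for some radius $s$ with $|t^{e_i}|<s<1$,
$$|\varphi_m|s^m>|\varphi_l|s^l\qquad\text{for all }l\ne m.$$

Every nonzero section has at least one charge on each annulus. Multiplication by a scalar does not change the charges.

**Proposition 2.4.** *Suppose that $\varphi$ has simple zeros and has two charges on the $i$th annulus that are incongruent modulo $p$. If a $p$-primary class $\beta\in\operatorname{Br}H$ splits at every zero of $\varphi$, then $\beta$ splits over $H_i$.*

**Proof.** By the theory of Newton polygons, the number of zeros between the two radii is the difference of the two charges, which is prime to $p$. Hence some zero has degree prime to $p$ over $H_i$. The assertion follows by restriction and corestriction. ∎

## 3. Irrationality of Moduli Spaces

Let $\mathcal C$ be a model with tails, let $\Lambda$ be balanced, and let $p\mid r$. We denote the extension of $\Lambda$ to $\mathcal C$ by the same letter. We shall construct a family of absolute values on an extension of $K(\mathcal T)$, parametrized by the cube $\square=[0,1]^{p+1}$.

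For $I\subset\{0,\dots,p\}$ put $\Lambda_I=\Lambda(-\sum_{i\in I}G_i)$. Twist $\Lambda$ by the $r$th power of a sufficiently ample bundle on $\mathcal C$. This keeps it balanced and does not change the moduli space. We may then assume that Proposition 2.1 applies and that, for every $I$ and every component $Y$ of the special fibre:

- $\Lambda_I$ is generated by global sections;
- $\Lambda_I|_Y$ is very ample;
- the map $H^0(\mathcal C,\Lambda_I)\to H^0(Y,\Lambda_I|_Y)$ is surjective.

Let $\psi_I$ be the linear combination of an $R$-basis of $H^0(\mathcal C,\Lambda_I)$ with indeterminate coefficients $\xi_{I,\nu}$. Introduce further indeterminates $T_0,\dots,T_p,a,b$, put $k=K(\xi,T,a,b)$, and consider the section
$$\psi=\sum_I\Bigl(\prod_{i\notin I}T_i\Bigr)\psi_I\ \in\ H^0(C,\Lambda)\otimes k.\tag{3.1}$$
Its divisor $D$ is generic over $K$, owing to the term with $I=\varnothing$.

For $\theta\in\square$, let $k_\theta$ be the completion of $k$ for the Gauss absolute value $|\cdot|_\theta$ with
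$$|\xi_{I,\nu}|_\theta=|a|_\theta=|b|_\theta=1,\qquad |T_i|_\theta=|t^{e_i}|^{\theta_i}.$$
Its residue field $\tilde k_\theta$ is purely transcendental over $F$, and the residues of the $\xi_{I,\nu}$, $a$, and $b$ belong to a system of independent generators.

**Lemma 3.1.**

1. *If $\theta_i=0$, then the only charge of $\psi$ on the $i$th annulus is $0$. If $\theta_i=1$, then the only charge is $1$.*
2. *Every point of $D$ over $k_\theta$ is defined over an unramified extension. The residue fields of these extensions are:*
   - *the fields $\tilde k_\theta\otimes F_i$, one for each $i$ with $0<\theta_i<1$;*
   - *fields that are regular over $F$ and have degree divisible by $p$ over $\tilde k_\theta$.*

**Proof.** Put $I_\theta=\{i:\theta_i>0\}$. At the $i$th node, separate the terms of (3.1) with $i\notin I$ from those with $i\in I$. This gives
$$\psi=T_i\psi'+z\psi'',\tag{3.2}$$
where $\psi'$ and $\psi''$ are power series in $z$ and $w$ with integral coefficients.

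Both series are units. Indeed, $\psi'$ contains the generic section indexed by $I_\theta\setminus\{i\}$ with a unit coefficient, and the corresponding bundle is generated by its sections at the node. The same holds for $\psi''$ and $I_\theta\cup\{i\}$.

Thus the charge is $0$ at radii $s<|T_i|_\theta$ and is $1$ at radii $s>|T_i|_\theta$. This proves assertion 1. If $0<\theta_i<1$, it also shows that $\psi$ has exactly one zero on each of the $p$ conjugate annuli. These zeros form one point of $D$, with field of definition $k_\theta\otimes K_i$.

Now let $Y$ be a component of the special fibre. We reduce $\psi$ along $Y$ and consider the terms of (3.1) that survive.

If $Y$ is not a tail, the surviving terms are those with $I\supset I_\theta$. All of them are sections of $\Lambda_J$ with $J=I_\theta$.

If $Y=C_i$, we first divide $\psi$ by $T_i$. For $\theta_i<1$, the surviving terms have $i\notin I$ and $I\supset J=I_\theta\setminus\{i\}$. For $\theta_i=1$, the terms with $I\supset I_\theta$ survive as well. Since $T_i/t^{e_i}$ is then a unit and $t^{e_i}\in\mathcal O(-G_i)$, all surviving terms are sections of $\Lambda_J$ with $J=I_\theta$, up to the common scalar factor.

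In every case the term $\psi_J$ itself survives. So the reduction of $\psi$ is a generic section of the very ample bundle $\Lambda_J|_Y$, whose degree is divisible by $p$. Its zero scheme is étale over $\tilde k_\theta$ and avoids the singular points of the special fibre. The universal zero scheme is a vector bundle over the geometrically integral curve $Y$. Hence the zero scheme of the reduction is the spectrum of a field regular over $F$. By Hensel's lemma it lifts to an unramified point of $D$.

The degrees of the bundles $\Lambda_J|_Y$ just obtained add up to
$$n-p\cdot\#\{i:\theta_i>0\}+p\cdot\#\{i:\theta_i=1\}.$$
Together with the zeros on the annuli, we have found all $n$ zeros of $\psi$. ∎

Let $Q=(a,b)_p$ be the symbol algebra of degree $p$ over $k$. Put
$$A=Q\otimes M_{r/p},\qquad W=k(X(D,A)).$$
By Proposition 2.1, the field $W$ contains $K(\mathcal T)$.

We extend $|\cdot|_\theta$ to $W$. Let $k'$ be the Galois extension of $k$ generated by the splitting field of $D$ and the $p$th roots of $a$ and $b$. Then $k'W=k'(\eta)$, where $\eta$ denotes the affine coordinates of $\alpha_1,\dots,\alpha_n$. Extend $|\cdot|_\theta$ to $k'$ in any way, take the Gauss absolute value on $k'(\eta)$ with all radii equal to $1$, and restrict it to $W$.

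The field $W$ is the field of invariants of $\operatorname{Gal}(k'/k)$. This group acts on the coefficients, permutes the $\alpha_j$, and transforms them through a subgroup $(\mathbb Z/p)^2\subset PGL_r(R)$. The last two operations preserve Gauss absolute values. Therefore the absolute value on $W$ does not depend on the extension to $k'$.

In particular, for $f\in W$ the number $|f|_\theta^{[k':k]}$ is the Gauss absolute value of the norm of $f$ from $k'(\eta)$ to $k(\eta)$. Hence $|f|_\theta$ is continuous in $\theta$.

Denote the completion of $W$ by $W_\theta$. Since $D$ and $Q$ are unramified over $k_\theta$, the field $W_\theta$ is admissible and
$$\tilde W_\theta=\tilde k_\theta\bigl(X(\tilde D,\tilde A)\bigr),\tag{3.3}$$
where $\tilde D$ and $\tilde A$ are the reductions of $D$ and $A$.

**Lemma 3.2.** *Let $H$ be $W_\theta$ or a Gauss extension of $W_\theta$. Every element of $B(H)$ can be written as*
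$$j[Q]+\kappa,\qquad j\in\mathbb Z/p,\quad\kappa\in B(K),$$
*and $j$ is uniquely determined. If $\theta\in\partial\square$, then $j=0$.*

**Proof.** All classes in question are unramified. By Proposition 2.2, and because Brauer groups inject under purely transcendental extensions, it suffices to prove the assertion with $\tilde W_\theta$, $\tilde Q$, and $F$ in place of $H$, $Q$, and $K$.

Put $W'=\tilde W_\theta(SB(\tilde Q))$. By (3.3), this field is purely transcendental over $\tilde k_\theta(SB(\tilde Q))$, since a Weil restriction of a projective space is rational. The variety $SB(\tilde Q)$ is stably birational to the variety given by the norm equation
$$N_{\tilde k_\theta(a^{1/p})/\tilde k_\theta}(x)=b,$$
and this equation can be solved for the indeterminate $b$. Hence $W'$ is stably rational over $F$, and $B(W')=B(F)$.

By Amitsur's theorem [17], the kernel of $\operatorname{Br}\tilde W_\theta\to\operatorname{Br}W'$ is generated by $[\tilde Q]$. This proves that every element of $B(\tilde W_\theta)$ has the required form.

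By Lemma 3.1 and Proposition 2.3, the group $\operatorname{Br}\tilde k_\theta$ injects into $\operatorname{Br}\tilde W_\theta$. For $j\ne0$, the class $j[\tilde Q]$ is ramified along $a=0$ and so does not come from $F$. This proves the uniqueness of $j$.

Finally, let $\theta_i\in\{0,1\}$ for some $i$. By Lemma 3.1, the field $\tilde k_\theta\otimes F_i$ does not occur among the fields of the points of $\tilde D$, and each field that does occur remains a field after tensoring with $F_i$. The preceding argument therefore applies over $F_i$. It shows that $j[\tilde Q]+\kappa$ does not split over $\tilde W_\theta\otimes F_i$ unless $j=0$. ∎

**Theorem 3.1.** *Let $C$ be a curve over $K$ that has a rational point and a model with tails. If $\Lambda$ is balanced and $p\mid r$, then $SU_C(r,\Lambda)$ is not retract rational over $K$.*

**Proof.** Assume the contrary. Then $\mathcal T$ is retract rational. Thus there are dense open subsets $\mathcal T_0\subset\mathcal T$ and $V\subset\mathbb A^N$, and morphisms
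$$\iota:\mathcal T_0\to V,\qquad\pi:V\to\mathcal T_0,\qquad\pi\iota=\mathrm{id}.$$
Let $q=(q_1,\dots,q_N)\in V(W)$ be the image under $\iota$ of the point $\operatorname{Spec}W\to\mathcal T_0$.

Let $O$ be the local ring of $W[y_1,\dots,y_N]$ at $y=0$. Then $\pi(q+y)$ is an $O$-point of $\mathcal T$. The inverse image of $\mathcal D$ is the divisor of a section $\varphi\in H^0(C,\Lambda)\otimes O$. Let $\beta\in\operatorname{Br}O$ be the $p$-primary component of the inverse image of $[\mathcal A]$. The class $\beta$ splits at the zeros of $\varphi$. At $y=0$, the section $\varphi$ is a nonzero multiple of $\psi$, and $\beta=[Q]$.

Choose $\rho_*>0$ such that $\rho_*\ge|q_\nu|_\theta$ for all $\nu$ and $\theta$, and put
$$\Omega=\square\times[0,\rho_*].$$
We call $\square\times\{0\}$ the bottom of $\Omega$, $\square\times\{\rho_*\}$ the top, and $\partial\square\times[0,\rho_*]$ the sides.

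For $\omega=(\theta,\rho)\in\Omega$, the formula
$$\Bigl|\sum f_Jy^J\Bigr|_\omega=\max_J|f_J|_\theta\,\rho^{|J|}$$
defines a multiplicative seminorm on $O$. For each $f\in O$, the function $\omega\mapsto|f|_\omega$ is continuous. Let $H_\omega$ be the corresponding complete field. It equals $W_\theta$ for $\rho=0$ and is a Gauss extension of $W_\theta$ for $\rho>0$.

We first use the charges to construct a map $\Omega\to\square$. Let $S_i$ be the set of $\omega$ such that $\varphi$, regarded over $H_\omega$, has a charge divisible by $p$ on the $i$th annulus. Let $S_i'$ be the set of $\omega$ such that it has a charge prime to $p$ there. These two sets cover $\Omega$.

They are open. Indeed, expand $\varphi$ in a basis of $H^0(\mathcal C,\Lambda)$. The absolute values of the coefficients are bounded on $\Omega$. Hence, for a fixed radius $s$, the continuous functions $|\varphi_m|_\omega s^m$ tend to zero uniformly in $\omega$ as $m\to\pm\infty$. Locally on $\Omega$, Definition 2.3 therefore involves only finitely many strict inequalities.

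By Urysohn's lemma there is a continuous function $\chi_i:\Omega\to[0,1]$ that equals $0$ outside $S_i'$ and equals $1$ outside $S_i$. Put
$$\chi=(\chi_0,\dots,\chi_p):\Omega\to\square,\qquad U=\chi^{-1}(\square\setminus\partial\square).$$
By assertion 1 of Lemma 3.1, the restriction of $\chi$ to the bottom maps each face of $\square$ into itself. By linear homotopy, it induces a self-map of the sphere $\square/\partial\square$ that is homotopic to the identity.

If $\omega\in U$, then $\omega\in S_i\cap S_i'$ for every $i$, and Proposition 2.4 gives $\beta\in B(H_\omega)$. By Lemma 3.2,
$$\beta=j(\omega)[Q]+\kappa\quad\text{in }\operatorname{Br}H_\omega,\qquad\kappa\in B(K),\tag{3.4}$$
with a uniquely determined $j(\omega)\in\mathbb Z/p$.

Let us show that $j$ is locally constant on $U$. For fixed $j$ and $\kappa$, the class $\beta-j[Q]-\kappa$ is represented by an Azumaya algebra $\mathcal B$ over $O$. It suffices to prove that the set of $\omega$ for which $\mathcal B$ splits over $H_\omega$ is open.

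A central simple algebra splits if and only if it contains an element whose reduced characteristic polynomial has a simple root in the ground field. If $\mathcal B$ splits over $H_\omega$, choose an element whose polynomial $\sum d_lX^l$ has $0$ as a simple root. Then $d_1\neq0$ and
$$|d_0|^{l-1}|d_l|<|d_1|^l\qquad\text{for all }l\ge2.\tag{3.5}$$
The image of $O$ is dense in $H_\omega$ if $\rho=0$, and the fraction field of $O$ is dense in $H_\omega$ if $\rho>0$. So we can approximate our element by one defined over the respective ring, preserving (3.5). The inequalities then hold in a neighbourhood of $\omega$. They imply that the polynomial has a unique root of smallest absolute value, which is simple and lies in the complete field. This proves that the set is open.

Next we find the values of $j$ on the boundary of $\Omega$. On the bottom, $\beta=[Q]$, so $j=1$ at all points of $U$. On the sides, $j=0$ at all points of $U$ by Lemma 3.2.

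On the top, $|q_\nu|_\theta\le\rho_*$. The Gauss absolute value of radius $\rho_*$ in the variables $y$ therefore coincides with that in the variables $y'=q+y$. Thus $H_\omega$ contains the Gauss extension $H_*$ of $K$ in the variables $y'$. The point $\pi(y')$ is defined over $H_*$, and hence so are $\beta$ and, up to a scalar, $\varphi$. If $\omega\in U$, we can apply Proposition 2.4 over $H_*$ and obtain
$$\beta\in B(H_*)=B(K).$$
So $j=0$ at all points of $U$ on the top as well.

Write $U=U_0\sqcup U_1$, where $j=0$ on $U_0$ and $j\ne0$ on $U_1$. Both sets are open. Define a map
$$\Phi:\Omega\to\square/\partial\square$$
to be $\chi$ on the closed set $\Omega\setminus U_0$ and the base point on the closed set $\Omega\setminus U_1$. These sets cover $\Omega$, and the two definitions agree on their intersection $\Omega\setminus U$. Hence $\Phi$ is continuous.

The map $\Phi$ equals $\chi$ on the bottom and is constant on the sides and the top. It follows that the identity map of the sphere $\square/\partial\square$ is homotopic to a constant. This contradiction proves the theorem. ∎

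**Theorem 3.2.** *Let a prime $p$ divide $r\ge2$ and $d$.*

1. *Let $k_0$ be any field of characteristic zero, let $g\ge p^2-1$, and let $m\ge1$. For the generic pointed curve $(C,P_1,\dots,P_m)$ of genus $g$, the space $SU_C(r,\mathcal O(dP_1))$ is not retract rational over $k_0(M_{g,m})$.*
2. *For the curve (2.1) in case* (i)*, the space $SU_C(r,\mathcal O(dP))$ is not retract rational over $\mathbb Q$, nor even over $\mathbb Q_\ell$.*
3. *For the curve (2.1) in case* (ii)*, the space $SU_C(r,\mathcal O(dP))$ is not retract rational over $\mathbb C(\tau)$.*

*In particular, none of these spaces is stably rational over the indicated field.*

**Proof.** In assertions 1 and 2, the ground field is contained in the field $K$ of Example 2.1 or Example 2.2(i), respectively. Retract rationality is preserved by extensions of the ground field, so Theorem 3.1 applies.

In assertion 3, a retraction over $\mathbb C(\tau)$ would be defined over $k_0(\tau)$ for some finitely generated field $k_0\subset\mathbb C$ containing $\zeta_p$. We then apply Theorem 3.1 to the field $K$ of Example 2.2(ii). ∎

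**Remark 3.1.** For $p=2$, the choice $\deg h=2g-5$ in (2.1) gives examples over $\mathbb Q$ in every genus $g\ge3$. The curve in the introduction corresponds to $\ell=3$, $u=2$, and $h=x$. All its Weierstrass points are rational, so a level two structure does not remove the obstruction.

**Remark 3.2.** For the generic pointed curve of genus $g\ge2$, the space $SU_C(2,\mathcal O(dP_1))$ is rational over the field of definition if and only if $d$ is odd or $g=2$. For odd $d$ it is rational by [3, 4]. For even $d$ and $g=2$ it is open in the projective space $|2\Theta|$ by [5]. In all other cases it is not stably rational, by Theorem 3.2.
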